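\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ball}{\mathbf{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{abstract}
Let $A$ be an invertible real $d\times d$ matrix and $\Gamma$ a lattice in $\R^d$. We determine all pairs $(A,\Gamma)$ for which there exists a function $\psi$ such that
\[
\bigl\{ |\det A|^{j/2}\,\psi(A^j\cdot-\gamma) \mid j\in\Z,\ \gamma\in\Gamma \bigr\}
\]
is an orthonormal basis of $L^2(\R^d)$. This solves the existence problem for orthonormal wavelets.

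We also determine the pairs for which every orthonormal wavelet satisfies the Calder\'on sum formula. Contrary to two conjectures, the formula can fail, and wavelets can exist where wavelet sets do not. Both happen for $A=\diag(2,1/2)$ and $\Gamma=\Z^2$.
\end{abstract}

\title[Orthonormal Wavelets for Arbitrary Dilations]{Orthonormal Wavelet Bases for Arbitrary Dilations and Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The bases of Haar, Shannon and Daubechies are produced from one function by a dilation and a lattice of translations. The recipe makes sense for every $A\in GL_d(\R)$ and every full-rank lattice $\Gamma\subseteq\R^d$. A function $\psi\in L^2(\R^d)$ is an \emph{orthonormal wavelet} for $(A,\Gamma)$ if
\begin{equation}\label{eq:system}
\bigl\{ |\det A|^{j/2}\,\psi(A^j\cdot-\gamma) \mid j\in\Z,\ \gamma\in\Gamma \bigr\}
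\end{equation}
is an orthonormal basis of $L^2(\R^d)$. The following question goes back to Wang~\cite{Wang} and Speegle~\cite{Speegle}; see also the survey~\cite{BRopen}.

\smallskip
\emph{For which pairs $(A,\Gamma)$ does an orthonormal wavelet exist?}
\smallskip

Write $B=A^T$, and let $L$ be the dual lattice of $\Gamma$. The existence results for general pairs come from \emph{wavelet sets}. These are sets that tile $\R^d$ both under translation by $L$ and under the powers of $B$; their normalized indicator functions are Fourier transforms of wavelets. Dai, Larson and Speegle~\cite{DLS} constructed wavelet sets for all expanding $A$, and Ionascu and Wang~\cite{IW} decided when they exist in the plane. The best result so far is due to Bownik and Speegle~\cite{BS}. If $|\det B|>1$ and $\ball$ denotes the closed unit ball, then a wavelet set exists if and only if
\begin{equation}\label{eq:BS}
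\sum_{j\ge1}\frac1{\#(B^jL\cap\ball)}=\infty .
\end{equation}
For $|\det B|<1$ one replaces $B$ by $B^{-1}$, and for $|\det B|=1$ there are no wavelet sets.

It has been conjectured that a pair with an orthonormal wavelet always has a wavelet set, so that \eqref{eq:BS} would answer the question~\cite{BRopen,BS}. A related conjecture of Bownik and Lemvig~\cite{BL} asserts that every orthonormal wavelet satisfies the \emph{Calder\'on sum formula}
\begin{equation}\label{eq:calderon}
\sum_{j\in\Z}|\hat\psi(B^j\xi)|^2=\vol(\R^d/\Gamma)\qquad\text{a.e.}
\end{equation}
This formula is known under additional hypotheses on the pair, which cover all expanding matrices~\cite{HLW,BL}, and under an additional hypothesis on $\psi$~\cite{EvV}.

In this paper we answer the question for all pairs in all dimensions, and we find the exact range of validity of \eqref{eq:calderon}. Both conjectures are false. The arithmetic nature of the answer is already visible for diagonal matrices in the plane.

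\medskip
\noindent\textbf{Theorem 0.} \emph{Let $a,b>1$, $A=\diag(a,1/b)$ and $\Gamma=\Z^2$. An orthonormal wavelet for $(A,\Gamma)$ exists if and only if $a^n\in\Z$ or $b^n\in\Z$ for some $n\geq1$. None of these wavelets satisfies \eqref{eq:calderon}, and there is no wavelet set.}
\medskip

Thus $\diag(2,1/2)$ and $\diag(2,2/3)$ admit wavelets, whereas $\diag(3/2,2/3)$ does not. In general a wavelet exists precisely when some power $B^m$, $m\ne0$, maps a subgroup $\Lambda$ of $L$ into itself, and the map induced by $B^{-m}$ on $\R^d/\spn\Lambda$ increases volume and satisfies \eqref{eq:BS}. The full statements are Theorems~\ref{thm:exist} and~\ref{thm:cald}. We add some comments on the proofs and their sources.

(i) The construction resembles the triangular scheme by which Gr\"ochenig and Rottensteiner~\cite{GR} obtained orthonormal bases in the orbits of representations of nilpotent groups. They index the basis by a quasi-lattice, which need not be a group, and they tile a quotient space. Orthogonality and completeness are then checked along a flag, one variable after the other, so that the basis in one variable may depend on the preceding ones. The system \eqref{eq:system} is the orbit of a quasi-lattice in $\R^d\rtimes_A\Z$, and our flag is $\{0\}\subseteq\spn\Lambda\subseteq\R^d$. We tile in the quotient and let the tile decide which functions are used along $\spn\Lambda$.

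(ii) Along $\spn\Lambda$ we exploit that $\Z$ can be partitioned into arithmetic progressions of small total density. Bownik and Rzeszotnik~\cite{BRspec} used this to obtain generalized shift-invariant bases that violate the analogue of \eqref{eq:calderon}, and F\"uhr and Lemvig~\cite{FL} developed the idea further. Their systems have an independent generator for each lattice. Here all generators must be dilates of one function, and the quotient variable provides the room for this. The tiles in the quotient are selected by a variant of the method of~\cite{BS}.

(iii) The converse is the harder half, because nothing is assumed about $\psi$. Two scales can overlap in frequency only if the corresponding lattices $B^iL$ and $B^jL$ have a nonzero vector in common, as was observed in dimension one by Chui and Shi~\cite{CS}. We control all these intersections at once by Schmidt's bound for the zeros of linear recurrences~\cite{Schmidt} and Krull's intersection theorem. An averaging argument on a compact group then gives \eqref{eq:calderon}.

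\smallskip
Outlook: The converse uses the orthogonality of different scales in an essential way. We do not know for which pairs there is a Parseval frame of the form \eqref{eq:system}.

The paper is organized as follows. Section~2 presents an explicit wavelet for a dilation of determinant one. Section~3 collects the tools. Section~4 contains the two main theorems and their proofs. Section~5 gives examples, among them Theorem~0.

\section{Warm-Up}

Let $A=B=\diag(2,1/2)$ and $\Gamma=L=\Z^2$. On the Fourier side the dilation is $Df(\xi)=f(\xi_1/2,2\xi_2)$, and translations become modulations.

Choose points $(a_n,b_n)\in\Z^2$, $n\ge1$, such that
\begin{equation}\label{eq:partition}
\Z^2=\bigsqcup_{n\ge1}\,(a_n+2^n\Z)\times\{b_n\}.
\end{equation}
To do so, enumerate $\Z^2$ and let $(a_n,b_n)$ be the first point outside the previous $n-1$ sets. Those sets are invariant under $2^n\Z\times\{0\}$, so the $n$-th set misses them. Put $I=[-1,-\frac12)\cup[\frac12,1)$.

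\begin{ex}\label{ex:warm}
The function $\psi$ with Fourier transform
\[
g(\xi)=\sum_{n\ge1}2^{-n/2}\,e^{2\pi i a_n2^{-n}\xi_1}\,1_{[b_n,b_n+1)}(2^{-n}\xi_1)\,1_I(2^n\xi_2)
\]
is an orthonormal wavelet for $(A,\Z^2)$.
\end{ex}

\begin{proof}
The sets $2^{-n}I$, $n\geq 1$, partition $[-\frac12,\frac12)$ up to a null set. Hence $\sum_{k\in\Z^2}|g(\xi+k)|^2=1$ a.e., and the modulates of $g$ by $\Z^2$ are orthonormal. Let $W$ be their closed span.

We treat the variable $\xi_2$ first. Its exponentials span $L^2(-\frac12,\frac12)$, so they separate the summands of $g$. This gives $W=\bigoplus_nD^nV_n$ with
\[
V_n=\overline{\spn}\,\bigl\{e^{2\pi i a\xi_1}1_{[b_n,b_n+1)}(\xi_1)\mid a\in a_n+2^n\Z\bigr\}\otimes L^2(I).
\]
Now we treat $\xi_1$. The functions $e^{2\pi ia\xi_1}1_{[b,b+1)}(\xi_1)$, $(a,b)\in\Z^2$, form an orthonormal basis of $L^2(\R)$. By \eqref{eq:partition}, $\bigoplus_nV_n=L^2(\R\times I)$. The dilates of $\R\times I$ tile the plane. Therefore the spaces $D^jV_n$ are mutually orthogonal with sum $L^2(\R^2)$, and so are the spaces $D^jW$.
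\end{proof}

We make the following observations.

(a) On $[b,b+1)\times I$ the sum in \eqref{eq:calderon} equals $\sum_{n:\,b_n=b}2^{-n}$, which is less than $1$.

(b) In the variable $\xi_1$ we used that the lattices $2^n\Z$ are nested. This is the role of the invariant subgroup $\Lambda$.

(c) In the variable $\xi_2$ we used that infinitely many dilates of a bounded set fit side by side into a torus. This is the role of the quotient.

\section{Some Tools from Fourier Analysis and Arithmetic}

A linear change of variables reduces everything to the case $\Gamma=L=\Z^d$, which we assume in Sections~3 and~4. Periodic functions are always understood to be measurable.

\subsection{Shift-Invariant Spaces}

Let $e_x(\xi)=e^{2\pi i\langle x,\xi\rangle}$ and $Df=|\det B|^{-1/2}f\circ B^{-1}$. With $g=\hat\psi$, the Fourier transform of \eqref{eq:system} is $\{D^j(e_\gamma g)\mid j\in\Z,\gamma\in\Gamma\}$. If this is an orthonormal basis, we also call $g$ a wavelet. For $u\in L^2(\R^d)$ put
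\[
[u]=\sum_{k\in L}|u(\cdot+k)|^2,\qquad C_u=\sum_{j\in\Z}|u\circ B^j|^2,\qquad W(u)=\overline{\spn}\{e_\gamma u\mid\gamma\in\Gamma\},
\]
and let $U(u)$ be the closed span of all $D^jW(u)$. Formula \eqref{eq:calderon} reads $C_g=1$.

We recall some standard facts. The space $W(u)$ is the closure of the set of products $pu$ with $p$ bounded and $L$-periodic. It does not change if $u$ is divided by $[u]^{1/2}$ where $[u]>0$. If finitely many sets $\{[u_i]>0\}$ are disjoint, then $W(\sum u_i)=\bigoplus W(u_i)$. The functions $e_\gamma u$ are orthonormal if and only if $[u]=1$ a.e.

Suppose that $[g]=1$. We write
\[
L_j=B^jL,\qquad g_j=g\circ B^{-j},\qquad W_j=D^jW(g),
\]
and $\Gamma_j$ for the dual lattice of $L_j$. Then $\sum_{k\in L_j}|g_j(\cdot+k)|^2=1$, and $W_j$ is invariant under $e_\gamma$ for $\gamma\in\Gamma_j$. The orthogonal projection onto $W_j$ is $P_jf=g_j\sum_{k\in L_j}(f\bar g_j)(\cdot+k)$. For a bounded Borel set $K$ this yields
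\begin{equation}\label{eq:trig}
\|P_j(e_{-x}1_K)\|^2=\sum_{k\in L_j}e^{-2\pi i\langle x,k\rangle}\int_{K\cap(K-k)}g_j(\xi)\,\overline{g_j(\xi+k)}\,d\xi ,
\end{equation}
where only finitely many terms are nonzero. For every ball $O$ we also have
\begin{equation}\label{eq:count}
\#(L_j\cap O)\int_K|g_j|^2\le\sum_{k\in L_j\cap O}\int_{K-O}|g_j(\xi+k)|^2\,d\xi\le|K-O| .
\end{equation}

\begin{lem}\label{lem:periodic}
If $W_0\perp W_j$, then $pg\perp W_j$ for every bounded $(L\cap L_j)$-periodic function $p$.
\end{lem}

\begin{proof}
Let $w\in W_j$. The integral $\int e_xg\bar w$ vanishes for $x\in\Gamma+\Gamma_j$, and hence for $x$ in the closure of this group. The closure is the dual group of $\R^d/(L\cap L_j)$. So the periodization of $g\bar w\in L^1$ over $L\cap L_j$ is zero, and $\int pg\bar w=0$.
\end{proof}

\subsection{Admissible Pairs}

Let $m\in\Z\setminus\{0\}$ and $T=B^m$, and let $\Lambda$ be a subgroup of $L$ with $T\Lambda\subseteq\Lambda$. Put $F=\spn_\R\Lambda$ and let $q:\R^d\to\R^d/F$ be the quotient map. Then $\bar L=q(L)$ is a lattice, and $T$ induces an invertible map $\bar T$ of the Euclidean space $\R^d/F$. We set
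\[
\nu=[L\cap F:\Lambda],\qquad\kappa=[\Lambda:T\Lambda],\qquad\rho=|\det\bar T|,\qquad N_l=\#(\bar T^{-l}\bar L\cap\ball),
\]
with $\rho=1$ if $F=\R^d$. Note that $|\det T|=\kappa\rho$.

\begin{dfn}\label{def:adm}
The pair $(m,\Lambda)$ is \emph{admissible} if
\[
\rho<1\qquad\text{and}\qquad\sum_{l\ge1}\frac1{N_l}=\infty .
\]
It is \emph{proper} if $T\Lambda\ne\Lambda$, that is, if $\kappa>1$.
\end{dfn}

A covering argument shows that another norm on $\R^d/F$ changes the $N_l$ only by bounded factors. Thus the definition does not depend on coordinates. For $\Lambda=\{0\}$ and $m=-1$ it is the condition of Bownik and Speegle.

\begin{lem}\label{lem:tiles}
Let $(m,\Lambda)$ be admissible, $\bar K\subseteq\R^d/F$ a ball, $n\ge1$ and $\eta>0$. There exist a finite set $J$ of integers $j\ge n$ and disjoint Borel sets $\bar E_j\subseteq\bar K$, $j\in J$, such that
\begin{itemize}
\item[(i)] $|\bar K\setminus\bigcup_j\bar E_j|<\eta$;
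\item[(ii)] the map $(j,\zeta)\mapsto\bar T^j\zeta+\bar L$ is injective on $\{(j,\zeta)\mid j\in J,\ \zeta\in\bar E_j\}$.
\end{itemize}
\end{lem}

\begin{proof}
Cover $\bar K$ by $M$ balls of radius $1/2$. Every coset of $\bar T^{-j}\bar L$ meets $\bar K$ in at most $MN_j$ points. Given a Borel set $S\subseteq\bar K$, select the lexicographically least point of $S$ in each coset that meets $S$. The selected points form a Borel set of measure at least $|S|/(MN_j)$.

Choose $t\geq1$ with $|\bar K|\rho^t/(1-\rho^t)<\eta/2$, and choose a residue class modulo $t$ on which $\sum1/N_j$ diverges. Run through the $j\ge n$ in this class. At each step let $E_j'$ be the set selected from the part of $\bar K$ that is not yet covered. The uncovered measure is multiplied by at most $1-1/(MN_j)$, so it drops below $\eta/2$ after finitely many steps. Let $J$ be the set of indices used.

The map $\zeta\mapsto\bar T^j\zeta+\bar L$ is injective on $E_j'$ and multiplies measure by $\rho^j$. Obtain $\bar E_j$ from $E_j'$ by removing the points whose image lies in the image of some $E_i'$ with $i>j$. Then (ii) holds, and the removed measure is at most
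\[
\sum_{j\in J}\ \sum_{i\in J,\,i>j}\rho^{i-j}|E_i'|\le|\bar K|\frac{\rho^t}{1-\rho^t}<\frac\eta2 .\qedhere
\]
\end{proof}

\subsection{Intersections of Dilated Lattices}

We use two published theorems.

\begin{thm}[Schmidt~\cite{Schmidt}]\label{thm:schmidt}
Let $(u_l)_{l\in\Z}$ be a nonzero complex linear recurrence sequence of order at most $t$. Suppose that no quotient of two distinct characteristic roots is a root of unity. Then the number of $l$ with $u_l=0$ is bounded by a constant that depends only on $t$.
\end{thm}

\begin{thm}[Krull, {\cite[Cor.~5.4]{Eisenbud}}]\label{thm:krull}
Let $\mathfrak a$ be an ideal of a commutative Noetherian ring and $\mathfrak M$ a finitely generated module. Then $\bigcap_n\mathfrak a^n\mathfrak M$ is annihilated by $1-x$ for some $x\in\mathfrak a$.
\end{thm}

\begin{lem}\label{lem:sml}
There are integers $m_0,R\ge1$ with the following property. For every $k\in\Q^d$ and every residue class modulo $m_0$, the relation $B^{-j}k\in\Q^d$ holds either for all $j$ in the class or for at most $R$ of them.
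\end{lem}

\begin{proof}
Let $\mathbb K$ be the field generated by the entries of $B$. An element $y\in\mathbb K$ is rational if and only if $y\otimes1=1\otimes y$ in $\mathbb K\otimes_\Q\mathbb K$. This ring is Noetherian because $\mathbb K$ is finitely generated, and it is reduced because the characteristic is zero. So it has finitely many minimal primes, and their intersection is zero. Their residue fields embed into $\C$. We obtain finitely many pairs of embeddings $\sigma_i,\tau_i:\mathbb K\to\C$ such that $y\in\Q$ if and only if $\sigma_i(y)=\tau_i(y)$ for all $i$. Consequently
\[
B^{-j}k\in\Q^d\iff\sigma_i(B)^{-j}k-\tau_i(B)^{-j}k=0\quad\text{for all }i .
\]
Consider the eigenvalues of all $\sigma_i(B)$ and $\tau_i(B)$. Choose $m_0$ divisible by the order of every root of unity that is a quotient of two of them. Along $j=r+m_0l$, each coordinate of the vectors on the right is a linear recurrence sequence in $l$ of order at most $2d$. It is either zero or satisfies the hypothesis of Theorem~\ref{thm:schmidt}.
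\end{proof}

A \emph{class} is a pair $c=(\epsilon,r)$ with $\epsilon\in\{1,-1\}$ and $r\in\Z/m_0\Z$. The $2m_0$ sets
\[
J_c=\{j\in\Z\mid j\equiv r \bmod m_0,\ \epsilon j>0\}
\]
partition $\Z\setminus\{0\}$.

\begin{prop}\label{prop:arith}
For $\epsilon=\pm1$ there is a subgroup $\Lambda^\epsilon\subseteq L$ with $B^{-\epsilon m_0}\Lambda^\epsilon\subseteq\Lambda^\epsilon$ such that the following holds. For every class $c=(\epsilon,r)$ put $F_c=B^r\spn_\R\Lambda^\epsilon$. Then there are subgroups $L\supseteq S_1\supseteq S_2\supseteq\cdots$ such that
\begin{itemize}
\item[(i)] $\bigcap_NS_N\subseteq F_c$;
\item[(ii)] for each $N$, every $k\in L$ belongs to $\bigl(S_N+(L\cap L_j)\bigr)\setminus S_N$ for at most $R$ indices $j\in J_c$ with $|j|>N$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Z_r$ be the rational subspace of those $k\in\Q^d$ for which $B^{-j}k\in\Q^d$ for all $j\equiv r$. The map $E=B^{\epsilon m_0}$ is an automorphism of $Z_0$. Regard
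\[
\mathfrak M=\sum_{l\ge0}E^l(L\cap Z_0)
\]
as a finitely generated $\Z[x]$-module on which $x$ acts by $E$, and put $\mathfrak N=\bigcap_nE^n\mathfrak M$. By Theorem~\ref{thm:krull} there is $p\in\Z[x]$ with $Ep(E)=\mathrm{id}$ on $\mathfrak N$. Hence $E^{-1}$ preserves $\Q\mathfrak N$ and satisfies a monic integer polynomial there. A basis of $\Q\mathfrak N$ therefore generates, under $\Z[E^{-1}]$, a finitely generated group that is mapped into itself by $E^{-1}$. Let $\Lambda^\epsilon$ be a positive integer multiple of this group that lies in $L$. Its span contains $\mathfrak N$ and is invariant under $B^{m_0}$, so $F_c$ is well defined.

Fix an integer representative $r$. Let $S_N$ be the group generated by the sets $L\cap L_j\cap Z_r$ with $j\in J_c$ and $|j|>N$. If $k$ lies in such a set and $j=r+\epsilon m_0l$, then $B^{-j}k\in L\cap Z_0$, and so $B^{-r}k\in E^l(L\cap Z_0)$. Thus for every $n$ we have $B^{-r}S_N\subseteq E^n\mathfrak M$ once $N$ is large. This gives $\bigcap_NS_N\subseteq B^r\mathfrak N\subseteq F_c$.

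For (ii), let $k=k_1+k_2\notin S_N$ with $k_1\in S_N$ and $k_2\in L\cap L_j$. Then $k_2\notin Z_r$, since otherwise $k_2\in S_N$. As $k_1\in Z_r$, it follows that $k\notin Z_r$, whereas $B^{-j}k\in\Q^d$. By Lemma~\ref{lem:sml} this happens for at most $R$ indices $j\equiv r$.
\end{proof}

\subsection{Partitions of Unity on Compact Groups}

Let $G$ be a compact metrizable Abelian group and $G_0$ a dense subset. Let $\varphi_j\ge0$, $j\in\Z$, be continuous functions on $G$ with $\sum_j\varphi_j=1$ on $G_0$. Then
\[
a=1-\sum_j\varphi_j
\]
is nonnegative on $G$, but in general it need not vanish outside $G_0$. Let $\Z\setminus\{0\}$ be partitioned into finitely many sets $J_c$, and write $u_c^n=\sum_{j\in J_c,\,|j|>n}\varphi_j$.

\begin{lem}\label{lem:compact}
Suppose that for each $c$ there are a closed subgroup $H_c\subseteq G$ and an upper semicontinuous, $H_c$-invariant function $b_c$ with $0\le b_c\le a$, such that
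\begin{itemize}
\item[(a)] for all $s\in G$ and $\eta>0$ there is $n$ with $u_c^n\le b_c(s)+\eta$ on a neighborhood of $s$;
\item[(b)] $\sup_{s\in G}\int_{H_c}u_c^n(s+h)\,dh\to0$ as $n\to\infty$.
\end{itemize}
Then $a=0$ on $G$.
\end{lem}

\begin{proof}
The function $a_n=1-\sum_{|j|\le n}\varphi_j=a+\sum_cu_c^n$ is continuous, and $a\le a_n$. We remove the indices $c$ one at a time. More precisely, we show by induction on the size of a set $\mathcal C$ of indices that
\begin{equation}\label{eq:peel}
a\le M_{\mathcal C}\sum_{c\notin\mathcal C}b_c\qquad\text{on }G
\end{equation}
for some constant $M_{\mathcal C}$. When $\mathcal C$ contains all indices, this is the assertion.

Fix $s\in G$ and $\eta>0$, and put $\beta=\eta+\sum_{c\notin\mathcal C}b_c(s)$. By (a) and semicontinuity there are an open set $\mathcal U\ni s$ and $n_0$ such that
\begin{equation}\label{eq:nbhd}
\sum_{c\notin\mathcal C}b_c\le\beta\quad\text{and}\quad\sum_{c\notin\mathcal C}u_c^n\le\beta\qquad\text{on }\mathcal U\text{ for }n\ge n_0 .
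\end{equation}
If $\mathcal C=\emptyset$, then $a_{n_0}\le\beta$ on $\mathcal U\cap G_0$. By continuity $a(s)\le a_{n_0}(s)\le\beta$, and $\eta\to0$ gives \eqref{eq:peel}.

Now let $\mathcal C=\{c_1,\dots,c_p\}$, and suppose that \eqref{eq:peel} holds for each $\mathcal C\setminus\{c_i\}$ with a common constant $M\ge1$. If $t,t'\in\mathcal U$ and $t-t'\in H_{c_i}$, then
\[
a(t)\le M\bigl(\beta+b_{c_i}(t)\bigr)=M\bigl(\beta+b_{c_i}(t')\bigr)\le M\bigl(\beta+a(t')\bigr).
\]
Choose an open neighborhood $\mathcal V$ of $0$ whose $(p+1)$-fold sum lies in $\mathcal U-s$. Let $t\in s+\mathcal V$ and $v=v_1+\dots+v_p$ with $v_i\in\mathcal V\cap H_{c_i}$. We apply the last inequality $p$ times, in either direction. With $M'=pM^p$ we obtain
\begin{equation}\label{eq:harnack}
a(t+v)\le M'\bigl(\beta+a(t)\bigr)\qquad\text{and}\qquad a(t)\le M'\bigl(\beta+a(t+v)\bigr).
\end{equation}

Let $\omega$ be the distribution of $v$ when the $v_i$ are independent and each $v_i$ is distributed according to the normalized restriction of the Haar measure of $H_{c_i}$ to $\mathcal V\cap H_{c_i}$. By (b) and Fubini's theorem,
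\[
\delta_n:=\sup_{t\in G}\sum_{c\in\mathcal C}\int u_c^n(t+v)\,d\omega(v)\longrightarrow0 .
\]
For $t\in G_0\cap(s+\mathcal V)$ we have $a(t)=0$. So \eqref{eq:nbhd} and the first inequality of \eqref{eq:harnack} give
\[
\int a_n(t+v)\,d\omega(v)\le(M'+1)\beta+\delta_n\qquad(n\ge n_0).
\]
The left side is continuous in $t$, so the bound also holds for $t=s$. Since $a\le a_n$, it follows that $\int a(s+v)\,d\omega(v)\le(M'+1)\beta$. The second inequality of \eqref{eq:harnack} now yields $a(s)\le M'(M'+2)\beta$. Letting $\eta\to0$ completes the induction.
\end{proof}

\section{Existence of Orthonormal Wavelets}

Our main theorems hold for every $A\in GL_d(\R)$ and every full-rank lattice $\Gamma$. Admissible pairs are those of Definition~\ref{def:adm}.

\begin{thm}[Existence]\label{thm:exist}
An orthonormal wavelet for $(A,\Gamma)$ exists if and only if there is an admissible pair $(m,\Lambda)$.
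\end{thm}

\begin{thm}[Calder\'on Formula]\label{thm:cald}
The following are equivalent:
\begin{itemize}
\item[(i)] every orthonormal wavelet for $(A,\Gamma)$ satisfies \eqref{eq:calderon};
\item[(ii)] there is no proper admissible pair.
\end{itemize}
\end{thm}

The proofs have three parts. We construct a wavelet from an admissible pair, we prove \eqref{eq:calderon} in the absence of proper admissible pairs, and we derive an admissible pair from \eqref{eq:calderon}.

\subsection{Constructing the Wavelet}

In this subsection $(m,\Lambda)$ is admissible. The groups $\Lambda_j=T^{-j}\Lambda$ increase with $j$, so a $\Lambda_j$-periodic function is $\Lambda_n$-periodic for $n\le j$.

Since $\rho<1$, the matrix $B$ has an eigenvalue $\lambda$ with $|\lambda|\ne1$. Choose a nonzero $\R$-linear map $\ell:\R^d\to\C$ with $\ell\circ B=\lambda\ell$, and put
\[
\theta=\max(|\lambda|,|\lambda|^{-1}),\qquad\Delta=\{\xi\mid1\le|\ell(\xi)|<\theta\}.
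\]
The sets $B^i\Delta$, $i\in\Z$, partition $\R^d$ up to a null set. For $g\in L^2(\R^d)$ define
\begin{equation}\label{eq:mass}
\mu(g)=\int_\Delta C_g=\sum_{i\in\Z}|\det B|^{-i}\int_{B^i\Delta}|g|^2 .
\end{equation}

\begin{dfn}
A function $g$ with $[g]=1$ is \emph{elementary} if $W(g)$ is a finite sum $\bigoplus_\alpha D^{i_\alpha}V_\alpha$ with $i_\alpha\in\Z$, where
\begin{itemize}
\item[(E1)] the $V_\alpha$ are mutually orthogonal closed subspaces of $L^2(K)$ for some bounded set $K\subseteq\Delta$;
\item[(E2)] each $D^{i_\alpha}V_\alpha$ is invariant under multiplication by bounded $L$-periodic functions;
\item[(E3)] for some $n$, each $V_\alpha$ is invariant under multiplication by bounded $\Lambda_n$-periodic functions.
\end{itemize}
\end{dfn}

\begin{prop}[Step 1. Orthonormality]\label{prop:ortho}
Elementary functions exist. If $g$ is elementary and $V=\bigoplus_\alpha V_\alpha$, then the system $\{D^j(e_\gamma g)\}$ is orthonormal, $U(g)=\bigoplus_jD^jV$, and $\mu(g)<\infty$.
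\end{prop}

\begin{proof}
Let $j\ne j'$. The spaces $D^{j+i_\alpha}V_\alpha$ and $D^{j'+i_\beta}V_\beta$ have disjoint supports if the exponents differ. If the exponents agree, then $\alpha\ne\beta$, and the spaces are orthogonal by (E1). This proves the orthonormality and the formula for $U(g)$. The sum in \eqref{eq:mass} has finitely many nonzero terms.

For the existence take $\Omega=k+[0,1)^d$, where $k\in L$ and $|\ell(k)|$ is so large that $\sup_\Omega|\ell|<\theta\inf_\Omega|\ell|$. The sets $B^i\Omega$ are disjoint, and at most two of them meet $\Delta$. Hence $g=1_\Omega$ is elementary with $V_i=L^2(\Delta\cap B^{-i}\Omega)$.
\end{proof}

\begin{prop}[Step 2. Exchange of Fibers]\label{prop:exchange}
Let $g$ be elementary, let $f\in L^2(\Delta)$ have bounded support, and let $\varepsilon>0$. There is an elementary function $g'$ with $\|g'-g\|<\varepsilon$ and
\begin{equation}\label{eq:gain}
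\dist(f,U(g'))\le(1-1/\nu)^{1/2}\dist(f,U(g))+\varepsilon .
\end{equation}
If $\kappa>1$, we can also achieve $\mu(g')<\mu(g)+\varepsilon$.
\end{prop}

\begin{proof}
Write $f=v+f_1$ with $v=\sum v_\alpha\in V$ and $f_1\perp V$. Then $\|f_1\|=\dist(f,U(g))$. Enlarge $K$ so that it also supports $f$, and choose a ball $\bar K\supseteq q(K)$. Let $n$ be so large that (E3) holds, let $\eta>0$, and take $J$ and $\bar E_j$ from Lemma~\ref{lem:tiles}. At the end we choose $n$ large and $\eta$ small.

\emph{The new spaces.} Let $\Phi$ be a $\Lambda$-periodic Borel set whose $\nu$ translates by $(L\cap F)/\Lambda$ partition $\R^d$. For $j\in J$ choose one of these translates, $\Phi_j$, such that the set
\[
E_j=q^{-1}(\bar E_j)\cap T^{-j}\Phi_j\qquad\text{satisfies}\qquad\int_{E_j}|f_1|^2\ge\frac1\nu\int_{q^{-1}(\bar E_j)}|f_1|^2 .
\]
The sets $E_j$ are disjoint, and $E_j$ is $\Lambda_j$-periodic. Let $V_j'$ be the closure of the set of functions $p1_{E_j}f_1$ with $p$ bounded and $\Lambda_j$-periodic. These are mutually orthogonal subspaces of $L^2(K)$. They are orthogonal to $V$, because $f_1\perp V$ and $V$ is invariant under $\bar p1_{E_j}$ by (E3).

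\emph{The new generator.} Suppose that $\xi\in T^jE_j$ and $\xi+k\in T^{j'}E_{j'}$ with $k\in L$. Lemma~\ref{lem:tiles}(ii) gives $j=j'$ and $k\in F$, and then $k\in\Lambda$ by the choice of $\Phi$. Two facts follow. First, the sets $T^jE_j+L$ are disjoint. Second, every bounded $\Lambda$-periodic function agrees on $T^jE_j$ with a bounded $L$-periodic function. With $u_j=D^{mj}(1_{E_j}f_1)$ we therefore have $D^{mj}V_j'=W(u_j)$, and the $L$-periodic sets $Y_j=\{[u_j]>0\}$ are disjoint up to null sets. Put $Y=\bigcup_jY_j$ and
\[
g'=1_{Y^c}\,g+\sum_{j\in J}1_{Y_j}[u_j]^{-1/2}u_j .
\]
Then $[g']=1$ and
\[
W(g')=\bigoplus_\alpha1_{Y^c}D^{i_\alpha}V_\alpha\ \oplus\ \bigoplus_{j\in J}D^{mj}V_j' .
\]
By (E2), $D^{-i_\alpha}(1_{Y^c}D^{i_\alpha}V_\alpha)$ is a closed subspace of $V_\alpha$. It inherits (E2) and (E3), since multiplication operators commute. Thus $g'$ is elementary, with $n$ replaced by $\max J$ in (E3).

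\emph{The estimates.} We measure $L$-periodic sets in $\R^d/L$. Since $Y_j\subseteq q^{-1}(\bar T^j\bar E_j)+L$, we have $|Y_j|\le M\rho^j|\bar E_j|$, where $1/M$ is the covolume of $\bar L$. Hence $|Y|\le M\rho^n|\bar K|$, which tends to $0$ as $n\to\infty$. Moreover $\|g'-g\|^2\le4|Y|$.

The space $U(g')$ contains $v'=\sum_\alpha D^{-i_\alpha}(1_{Y^c}D^{i_\alpha}v_\alpha)$ and all $1_{E_j}f_1$. We have
\[
\|v-v'\|^2=\sum_\alpha\int_{Y/L}[D^{i_\alpha}v_\alpha],
\]
which is small when $|Y|$ is small. Furthermore,
\[
\Bigl\|f_1-\sum_j1_{E_j}f_1\Bigr\|^2\le\Bigl(1-\frac1\nu\Bigr)\|f_1\|^2+\int_{K\cap q^{-1}(\bar K\setminus\bigcup\bar E_j)}|f_1|^2 ,
\]
and the last integral is small when $\eta$ is small. This proves \eqref{eq:gain}.

Finally, the $j$-th new summand of $g'$ is supported in $T^j\Delta$ and has squared norm $|Y_j|$. By \eqref{eq:mass},
\[
\mu(g')\le\mu(g)+\sum_{j\in J}(\kappa\rho)^{-j}|Y_j|\le\mu(g)+M\kappa^{-n}|\bar K| .
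\]
If $\kappa>1$, the last term tends to $0$.
\end{proof}

\begin{prop}[Step 3. Completeness]\label{prop:complete}
There exists a wavelet $g$. If $(m,\Lambda)$ is proper, then $g$ can be chosen so that $C_g=1$ fails.
\end{prop}

\begin{proof}
Fix an elementary function $g^0$. Let $\mathcal G_0$ be the set of all elementary functions if $\kappa=1$, and the set of those with $\mu(g)<\mu(g^0)+1$ if $\kappa>1$. Let $\mathcal G$ be its closure in $L^2(\R^d)$. Orthonormality is a closed condition, so every $g\in\mathcal G$ generates an orthonormal system.

Let $f\in L^2(\Delta)$ have bounded support, and let $\eta>0$. The set
\[
\{g\in\mathcal G\mid\dist(f,U(g))<\eta\}
\]
is open in $\mathcal G$, because a finite linear combination of the $D^j(e_\gamma g)$ depends continuously on $g$. It is dense, by repeated application of Proposition~\ref{prop:exchange} with small $\varepsilon$. Let $f$ run through a countable dense set and $\eta$ through a null sequence. Baire's theorem yields $g\in\mathcal G$ with $L^2(\Delta)\subseteq U(g)$. As $U(g)$ is invariant under $D^{\pm1}$, the function $g$ is a wavelet.

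If $\kappa>1$, Fatou's lemma gives $\int_\Delta C_g\le\mu(g^0)+1$. Since $\rho<1<\kappa$, the eigenvalues of $B$ do not all have the same modulus, and so $\ker\ell\ne\{0\}$. Thus $\Delta$ has infinite measure, and $C_g=1$ is impossible.
\end{proof}

\subsection{The Calder\'on Formula}\label{ss:cald}

In this subsection $g$ is an arbitrary wavelet. We use the classes $c$ and the subspaces $F_c$ of Proposition~\ref{prop:arith}, and we put
\[
Q_c^n=\sum_{j\in J_c,\,|j|>n}P_j,\qquad X_{c,i}=\overline{\spn}\,\{e_hw\mid h\in F_c^\perp,\ w\in W_i\}.
\]
The space $X_{c,i}$ is invariant under $e_y$ for every $y$ in the closure of $F_c^\perp+\Gamma_i$.

\begin{prop}[Step 1. Uniform Decay of the Tails]\label{prop:tails}
For every class $c$, every $i\in\Z$ and every $w\in X_{c,i}$,
\begin{equation}\label{eq:tails}
\sup_{\gamma\in\Gamma_i}\|Q_c^n(e_\gamma w)\|\longrightarrow0\qquad(n\to\infty).
\end{equation}
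\end{prop}

\begin{proof}
Conjugation by $D^i$ replaces the class $(\epsilon,r)$ by $(\epsilon,r-i)$, and $F_{(\epsilon,r-i)}=B^{-i}F_{(\epsilon,r)}$. We may therefore assume that $i=0$. The vectors $w$ with \eqref{eq:tails} form a closed subspace that is invariant under $e_\gamma$, $\gamma\in\Gamma$. So it suffices to treat $w=e_hg$ with $h\in F_c^\perp$.

Let $\Omega=[0,1)^d$. For $k\in L$ and a subgroup $S\subseteq L$, write $\chi_{k,S}$ for the indicator function of $\Omega+k+S$. Take $S_N$ from Proposition~\ref{prop:arith}, and let $S_\infty=\bigcap_NS_N$. Since $S_\infty\subseteq F_c$, the function $e_h$ is $S_\infty$-periodic. Hence
\[
e_hg=\sum_{k\in L/S_\infty}\chi_{k,S_\infty}\,p_k\,g
\]
in $L^2$, where the $p_k$ are $L$-periodic of modulus one. Each term is the $L^2$-limit of $\chi_{k,S_N}p_kg$ as $N\to\infty$. Thus it suffices to treat $w=\chi_{k,S}\,pg$, where $S=S_N$ and $p$ is $L$-periodic of modulus one.

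Let $j\in J_c$ and $S^{(j)}=S+(L\cap L_j)$. For $\gamma\in\Gamma$, the function $e_\gamma\chi_{k,S^{(j)}}p$ is $(L\cap L_j)$-periodic. By Lemma~\ref{lem:periodic}, $P_j$ annihilates its product with $g$. Therefore
\[
\|P_j(e_\gamma w)\|^2\le\|(\chi_{k,S^{(j)}}-\chi_{k,S})g\|^2=\sum_{k'\in S^{(j)}\setminus S}\int_{\Omega+k+k'}|g|^2 .
\]
Let $R_n(k')$ be the number of $j\in J_c$ with $|j|>n$ and $k'\in S^{(j)}\setminus S$. Summing over $j$, we obtain
\[
\sup_{\gamma\in\Gamma}\|Q_c^n(e_\gamma w)\|^2\le\sum_{k'\in L}R_n(k')\int_{\Omega+k+k'}|g|^2 .
\]
By Proposition~\ref{prop:arith}(ii), $R_n(k')\le R$ for $n\ge N$, and $R_n(k')\to0$ for each $k'$. Dominated convergence gives \eqref{eq:tails}.
\end{proof}

Let $\iota:\R^d\to\prod_{j\in\Z}\R^d/\Gamma_j$ be the diagonal map. Let $G$ be the closure of $G_0=\iota(\R^d)$, and let $H_c$ be the closure of $\iota(F_c^\perp)$. For $s=(s_j)\in G$ the spaces $e_{s_j}W_j$ are well defined. They are mutually orthogonal for $s\in G_0$, and by continuity for all $s\in G$.

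Given a bounded Borel set $K$ of positive measure, we put
\[
f=|K|^{-1/2}1_K,\qquad\varphi_j(s)=\|P_j(e_{-s_j}f)\|^2 .
\]
The $\varphi_j$ are continuous, and $\sum_j\varphi_j=1$ on $G_0$ because $g$ is a wavelet. For $k\in L_j$, the character $s\mapsto e^{2\pi i\langle s_j,k\rangle}$ is trivial on $G$ only if $k=0$, and it is trivial on $H_c$ only if $k\in F_c$. So \eqref{eq:trig} gives
\begin{equation}\label{eq:mean}
\int_G\varphi_j=\frac1{|K|}\int_K|g_j|^2 .
\end{equation}
Together with $2|zz'|\le|z|^2+|z'|^2$, it also gives
\begin{equation}\label{eq:partial}
\int_{H_c}\varphi_j(s+h)\,dh\le\frac{\beta_j}{|K|},\qquad\beta_j:=\#\bigl(L_j\cap F_c\cap(K-K)\bigr)\int_K|g_j|^2 ,
\end{equation}
for $j\in J_c$ and all $s\in G$. Since $\sum_j\varphi_j\le1$ on $G$ and $K$ is arbitrary, \eqref{eq:mean} implies
\begin{equation}\label{eq:bessel}
C_g\le1\qquad\text{a.e.}
\end{equation}

\begin{prop}[Step 2. Summability]\label{prop:sum}
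Suppose that there is no proper admissible pair, and that $|g|\ge\delta>0$ on $K$. Then $\sum_{j\in J_c}\beta_j<\infty$ for every class $c$.
\end{prop}

\begin{proof}
Let $c=(\epsilon,r)$. We use the notation of Section~3.2 for the pair $(m,\Lambda)=(-\epsilon m_0,\Lambda^\epsilon)$. Apart from finitely many terms, the indices in $J_c$ are $j=r+\epsilon m_0l$ with $l\ge1$. For these,
\[
L_j=B^rT^{-l}L,\qquad F_c=B^rF,\qquad|\det B|^j=|\det B|^r(\kappa\rho)^{-l}.
\]
The lattice $T^{-l}L\cap F$ contains $\Lambda$ with index $\nu\kappa^l$. Fix a bounded fundamental domain $\Sigma$ of $\Lambda$ in $F$. Then every coset of $T^{-l}L\cap F$ in $F$ has exactly $\nu\kappa^l$ points in $\Sigma$. Consequently
\[
\beta_j\lesssim\kappa^l\int_K|g_j|^2 ,
\]
where implied constants do not depend on $l$. By hypothesis, one of the following three cases occurs.

\emph{Case 1: $\kappa=1$.} Then $\sum\beta_j\lesssim\int_KC_g\le|K|$ by \eqref{eq:bessel}.

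\emph{Case 2: $\rho\ge1$.} A change of variables gives
\[
\beta_j\lesssim\rho^{-l}\int_{B^{-j}K}|g|^2\le\int_{B^{-j}K}|g|^2 .
\]
Since $\sum_j1_K(B^j\xi)\le\delta^{-2}C_g(\xi)\le\delta^{-2}$ a.e., we obtain $\sum\beta_j\lesssim\delta^{-2}\|g\|^2$.

\emph{Case 3: $\sum1/N_l<\infty$.} Identify $\R^d/F$ with $F^\perp$. Each point of $\bar T^{-l}\bar L\cap\ball$ has $\nu\kappa^l$ preimages in $T^{-l}L\cap(\Sigma+\ball)$. Hence $\#(L_j\cap O)\ge\kappa^lN_l$ for a fixed ball $O$. Now \eqref{eq:count} gives $\beta_j\lesssim1/N_l$.
\end{proof}

\begin{prop}[Step 3. Averaging]\label{prop:average}
If there is no proper admissible pair, then $C_g=1$ a.e.
\end{prop}

\begin{proof}
Let $K$ be a bounded Borel set of positive measure on which $|g|\ge\delta>0$. We verify the hypotheses of Lemma~\ref{lem:compact}. Condition (b) follows from \eqref{eq:partial} and Proposition~\ref{prop:sum}.

The number $a(s)=1-\sum_j\varphi_j(s)$ is the squared distance from $f$ to $\bigoplus_ie_{s_i}W_i$. Let $b_c(s)$ be the squared distance from $f$ to the span of the spaces $e_{s_i}X_{c,i}$, $i\in\Z$. Then $b_c\le a$ because $W_i\subseteq X_{c,i}$. The function $b_c$ is $H_c$-invariant because $X_{c,i}$ is invariant under the closure of $F_c^\perp+\Gamma_i$.

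Fix $s\in G$ and $\eta>0$. There are finitely many $w_i\in X_{c,i}$ and representatives $y_i\in\R^d$ of $s_i$ with
\begin{equation}\label{eq:approx}
\Bigl\|f-\sum_ie_{y_i}w_i\Bigr\|<b_c(s)^{1/2}+\eta .
\end{equation}
Let $\mathcal U$ be the set of $t\in G$ for which \eqref{eq:approx} holds with some representatives $y_i$ of $t_i$. This is an open neighborhood of $s$, and $b_c^{1/2}<b_c(s)^{1/2}+\eta$ on $\mathcal U$. Hence $b_c$ is upper semicontinuous.

If $t=\iota(x)\in\mathcal U$, then $y_i=x+\gamma_i$ with $\gamma_i\in\Gamma_i$. Therefore
\[
u_c^n(t)^{1/2}=\|Q_c^n(e_{-x}f)\|\le b_c(s)^{1/2}+\eta+\sum_i\|Q_c^n(e_{\gamma_i}w_i)\| .
\]
By Proposition~\ref{prop:tails}, the last sum is less than $\eta$ for large $n$, uniformly in $x$. Since $u_c^n$ is lower semicontinuous, the resulting bound extends from $\mathcal U\cap G_0$ to $\mathcal U$. This proves (a).

Lemma~\ref{lem:compact} now gives $\sum_j\varphi_j=1$ on all of $G$. Integrating and using \eqref{eq:mean}, we find $\int_KC_g=|K|$. By \eqref{eq:bessel}, $C_g=1$ a.e.\ on $K$, and hence a.e.\ on $\{g\ne0\}$. The function $C_g$ is $B$-invariant, and by completeness the sets $B^j\{g\ne0\}$ cover $\R^d$ up to a null set. Thus $C_g=1$ a.e.
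\end{proof}

\subsection{Proofs of the Main Theorems}

The last ingredient is essentially known; compare~\cite{LWWW} for the first assertion and~\cite{BS} for the second. We include the short proof.

\begin{lem}\label{lem:trivial}
If $[g]=1$ and $C_g=1$ a.e., then $|\det B|\ne1$, and one of the pairs $(\pm1,\{0\})$ is admissible.
\end{lem}

\begin{proof}
The function $h=g(\cdot/2)$ also satisfies $C_h=1$. If $|\det B|=1$, then
\[
2^d=\int|h|^2C_g=\int C_h|g|^2=1,
\]
which is false. So we can choose $m=\pm1$ such that $T=B^m$ has $\rho=|\det T|<1$. For every $\zeta\in\R^d$,
\[
|\ball|=\sum_{l\in\Z}\int_{\zeta+\ball}|g(T^l\xi)|^2\,d\xi .
\]
Each term tends to $0$ as $\zeta\to\infty$. The $l$-th term is at most $\rho^{|l|}$ for $l\le0$, and by \eqref{eq:count} it is at most $|2\ball|/N_l$ for $l\ge1$. If $\sum1/N_l$ were finite, dominated convergence would give $|\ball|=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
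An admissible pair yields a wavelet by Proposition~\ref{prop:complete}. Conversely, let $g$ be a wavelet. Either there is a proper admissible pair, or $C_g=1$ by Proposition~\ref{prop:average}. In the second case Lemma~\ref{lem:trivial} provides an admissible pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cald}]
Proposition~\ref{prop:average} shows that (ii) implies (i). Proposition~\ref{prop:complete} shows that (i) fails if (ii) fails.
\end{proof}

\section{Examples}

\begin{ex}[The Plane]\label{ex:plane}
Let $d=2$. A proper admissible pair has $\Lambda$ of rank one. In that case the quotient is a line, and $\rho<1$ implies that the $N_l$ are bounded. By Theorems~\ref{thm:exist} and~\ref{thm:cald} and Lemma~\ref{lem:trivial}, an orthonormal wavelet exists if and only if at least one of the following holds:
\begin{itemize}
\item[(i)] one of the pairs $(\pm1,\{0\})$ is admissible, which by~\cite{BS} means that a wavelet set exists;
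\item[(ii)] for some $m\ne0$, the matrix $B^m$ has an eigenvector in $L$ whose eigenvalue is an integer of modulus at least $2$, and its other eigenvalue has modulus less than $1$.
\end{itemize}
\end{ex}

\begin{proof}[Proof of Theorem 0]
Here $B=\diag(a,1/b)$ and $L=\Z^2$. For $l\ge1$, the lattice $B^{-l}L$ contains $a^{-l}\Z\times\{0\}$, and $B^lL$ contains $\{0\}\times b^{-l}\Z$. So the counting numbers grow exponentially in both directions, and (i) fails. By Lemma~\ref{lem:trivial}, no wavelet satisfies \eqref{eq:calderon}, and in particular there is no wavelet set. The eigenvectors of $B^m$ lie on the coordinate axes. Thus (ii) holds exactly when $a^m\in\Z$ for some $m>0$ or $b^{-m}\in\Z$ for some $m<0$.
\end{proof}

\begin{ex}[Dimension Three]
Let $\Gamma=\Z^3$. For $A=\diag(2,2/3,3/4)$ the pair $(1,\Z\times\{0\}^2)$ is admissible. So a wavelet exists, although $\det A=1$.

Now let $A=\diag(2,3/2,2/7)$. The eigenvalues of $B^m$ on $\spn\Lambda$ are algebraic integers. Hence either $\Lambda=\{0\}$, or $m>0$ and $\Lambda$ lies on the first axis. Since $\det A<1$, the condition $\rho<1$ forces $m>0$ in the first case as well. In both cases the second coordinate gives $N_l\ge(3/2)^{ml}$, so no wavelet exists. An integer eigenvalue alone is therefore not enough.
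\end{ex}

\begin{ex}[Conditions on the Eigenvalues]
If $(m,\Lambda)$ is proper, then $B^m$ acts on $\Lambda$ by an integer matrix whose determinant has modulus at least $2$. So $A$ or $A^{-1}$ has an eigenvalue that is an algebraic integer but not a unit. If there is no such eigenvalue, then \eqref{eq:calderon} holds for every lattice and every orthonormal wavelet, and the conjectured equivalence with wavelet sets is true.

If all eigenvalues of $A$ have modulus one, then $\rho=1$ for every pair, and no lattice admits an orthonormal wavelet. This includes the unipotent matrices, for which $\R^d\rtimes_A\Z$ is nilpotent.
\end{ex}

\end{document}
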